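\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsfonts}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\OO{\mathcal{O}}
\newcommand\B{\mathcal{B}}
\newcommand\PP{\mathcal{P}}
\newcommand\DD{\mathcal{D}}
\newcommand\Nm{\mathrm{N}}
\newcommand\ga{\mathfrak{a}}
\newcommand\gb{\mathfrak{b}}
\newcommand\gc{\mathfrak{c}}
\newcommand\gd{\mathfrak{d}}
\newcommand\gee{\mathfrak{e}}
\newcommand\gm{\mathfrak{m}}
\newcommand\gp{\mathfrak{p}}
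\newcommand\gq{\mathfrak{q}}
\newcommand\gz{\mathfrak{z}}
\newcommand\eps{\varepsilon}
\newcommand\vol{\operatorname{vol}}
\newcommand\Res{\operatorname{Res}}

\begin{document}
\title{Correlations of divisor functions along norm forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\psi_1,\dots,\psi_t$ be affine-linear maps from $\Z^d$ to the rings of integers of number fields $K_1,\dots,K_t$, whose linear parts have finite cokernels and pairwise distinct kernels. Let $F$ be the product of their norms. For every $k$ we obtain an asymptotic for the sum of the divisor function $\tau_k(F(x))$ over a convex body, and we prove Chowla's conjecture for $F$. The number of factors and the fields are arbitrary. Both results come from Gowers uniformity estimates along almost all lines of a prescribed direction in a number field.
\end{abstract}

\maketitle
\tableofcontents

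\section{Introduction}

Two old problems ask how the values of an integer polynomial $F$ factorise.

The first is to find an asymptotic for
$$\sum_{x\in[-N,N]^d\cap\Z^d}\tau_k(F(x)),$$
where $\tau_k(m)$ counts the ordered factorisations of $|m|$ into $k$ positive factors. In one variable Erd\H{o}s \cite{erdos} found the order of magnitude for $\tau=\tau_2$. Asymptotics are known mainly when the degree is small compared with the number of variables. Daniel \cite{daniel} reached degree four for binary forms, Blomer \cite{blomer} treated $\tau_k$ on incomplete norm forms of degree $k$ in $k-1$ variables, and Destagnol and Sofos \cite{ds} treated polynomials in many variables.

The second is Chowla's conjecture \cite{chowla}. It predicts that the Liouville function $\lambda(F(x))$ has mean zero unless $F$ is a constant multiple of a square.

For one class of polynomials both problems have been solved without any restriction on the degree, namely for products of pairwise non-parallel rational linear forms. For $\lambda$ this is due to Green, Tao and Ziegler \cite{gt-linear,gt-mobius,gtz}. For $\tau$ it is the theorem of Matthiesen \cite{matthiesen}, extended to other multiplicative functions in \cite{matthiesen2}. Our aim is to allow linear forms with algebraic coefficients. The polynomial is then a product of norms $\Nm(\psi_i(x))$ of maps $\psi_i$ with values in number fields $K_i$.

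Two situations of this kind are understood. In the first, the linear part $\dot\psi_i$ maps the kernel of every other $\dot\psi_j$ onto $K_i$, as happens for pairwise independent $K$-linear forms over a single field $K$. The correlation is then controlled by Gowers norms on the whole ring of integers. These were estimated by Sun \cite{sun} for bounded multiplicative functions and by Kai \cite{kai} for primes. In the second, a definite binary quadratic form is accompanied by rational linear forms. Here there are results of Frantzikinakis and Host \cite{fh} for bounded multiplicative functions, and of Green and Sawhney \cite{gs} and Achenjang and Woo \cite{aw} for primes.

In general $\dot\psi_i(\ker\dot\psi_j)$ may be a single line in a field of large degree $n$. One then needs uniformity along almost all lines parallel to it, although each of them contains only about $N$ of the $N^n$ integers in question. This does not follow from Gowers uniformity on the ring: a random function that is constant on each of the lines is a counterexample. The problem resembles that of uniformity in almost all intervals of length $X^{1/n}$, studied in \cite{mrttz}.

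We exploit the fact that in a number field, division changes the direction of a line. Most elements have a small factor $\delta$. If a multiplicative function is not uniform in the direction $\omega$, then removing this factor shows that it is not uniform in many of the directions $\omega/\delta$. These span the field, and concatenation shows that the function is not uniform on the ring. The extraction of a small factor goes back to Daboussi and K\'atai \cite{katai}. Concatenation was introduced by Tao and Ziegler \cite{tz} and made quantitative in \cite{pp,kuca,kkl}. Its use in Type II sums, for imaginary quadratic fields, is due to Green and Sawhney \cite{gs}.

For $\tau_k$ this argument loses factors that only a power saving on the ring can absorb. We obtain such a saving by showing that dual functions have level of distribution one. The resulting proof of the Main Theorem needs neither nilsequences nor a pseudorandom majorant.

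\subsection*{Notation and statement of the main results}
Let $K_i$ have degree $n_i$ and ring of integers $\OO_i$. We write $\Nm$ for the norm to $\Q$ and $[t]$ for $\{1,\dots,t\}$.

\begin{definition}[Systems of affine-linear maps]
An affine-linear map $\psi=\dot\psi+\psi(0)$ from $\Z^d$ to a ring of integers is \emph{full} if $\dot\psi$ has finite cokernel. A \emph{system} is a tuple $\Psi=(\psi_1,\dots,\psi_t)$ of full maps $\psi_i:\Z^d\to\OO_i$ such that the kernels of $\dot\psi_1,\dots,\dot\psi_t$ are pairwise distinct.
\end{definition}

If every $K_i$ is $\Q$, this is the finite complexity condition of \cite{gt-linear}. The fields, the linear parts and an integer $k\geq2$ are fixed throughout. The constant terms may depend on $N$, provided that their conjugates are $O(N)$.

Fix a partition $[t]=I_1\cup\dots\cup I_r$ and non-zero rationals $c_j$ such that the polynomials
$$F_j(x)=c_j\prod_{i\in I_j}\Nm(\psi_i(x))$$
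take integer values. We put $\tau_k(0)=\lambda(0)=0$ and $\lambda(-m)=\lambda(m)$. The \emph{local factors} are
$$\beta_p=\Big(1-\frac1p\Big)^{t(k-1)}\int_{\Z_p^d}\prod_{j=1}^r\tau_k\big(p^{v_p(F_j(\xi))}\big)\,d\xi .$$
Their product, taken in increasing order of $p$, will be seen to converge to a positive number.

\begin{mainthm}
For every system $\Psi$ and every convex body $\Omega\subseteq[-N,N]^d$,
$$\sum_{x\in\Omega\cap\Z^d}\ \prod_{j=1}^r\tau_k(F_j(x))
=\Big(\vol(\Omega)\prod_p\beta_p+o(N^d)\Big)\prod_{i=1}^t\frac{(n_i\log N)^{k-1}}{(k-1)!}.$$
The error term is uniform in $\Omega$ and in the constant terms.
\end{mainthm}

The theorem of \cite{matthiesen} is the case $k=2$, $r=t$, $K_i=\Q$. The case $r=1$ gives the divisor sum of a single polynomial. An example of degree twelve in three variables is
$$xyz\,(x^2+y^2)(y^2+z^2)(z^2+x^2)(x^3+2y^3+4z^3-6xyz).$$

For bounded functions, all factors but one may be arbitrary. We use Sun's notions of multiplicative and aperiodic functions on a ring of integers, which are recalled in Section \ref{final-section}.

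\begin{theorem}\label{bounded-theorem}
Let $\psi:\Z^d\to\OO_K$ be full, and let $f:\OO_K\to\C$ be an aperiodic multiplicative function with $|f|\leq1$. Fix $v_1,\dots,v_s\in\Z^d\setminus\ker\dot\psi$. Then
$$\sum_{x\in\Omega\cap\Z^d}f(\psi(x))\,G_1(x)\cdots G_s(x)=o(N^d),$$
uniformly over convex bodies $\Omega\subseteq[-N,N]^d$ and functions $G_l:\Z^d\to\C$ with $|G_l|\leq1$ and $G_l(x+v_l)=G_l(x)$.
\end{theorem}

\begin{corollary}[Chowla's conjecture]\label{chowla-cor}
For every system, the polynomial $F=F_1\cdots F_r$ satisfies $\sum_{x\in\Omega\cap\Z^d}\lambda(F(x))=o(N^d)$. The same holds for the product of $\Nm(\psi)$, with $\psi$ full, and any integer polynomials each of which is invariant under translation by some vector outside $\ker\dot\psi$.
\end{corollary}

The binary form attached to a polynomial $G$ is its resultant with a variable linear polynomial. Once the variable polynomial has large enough degree, both problems can be solved for every $G$ without repeated roots.

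\begin{corollary}[Resultants]\label{resultant-cor}
Let $G\in\Z[X]$ be non-constant and without repeated roots, and let its irreducible factors have degrees $n_1\geq\dots\geq n_t$. Let $m\geq\max(1,n_1-1,n_2)$, where $n_2=0$ if $t=1$. Let $P$ run over the integer polynomials of formal degree $m$ with coefficients in $[-N,N]$. Then, for some $C=C(G,m,k)>0$,
$$\sum_P\tau_k(\Res(G,P))\sim CN^{m+1}(\log N)^{t(k-1)},\qquad
\sum_P\lambda(\Res(G,P))=o(N^{m+1}).$$
\end{corollary}

The hypotheses exclude maps that are not full, such as those attached to irreducible binary forms of degree at least three. They also exclude equal kernels, and with them the sums $\sum_{m\leq N}\tau_k(m+a_1)\cdots\tau_k(m+a_t)$. For $t=2$ the asymptotic for these sums was recently established by Walsh \cite{walsh}; we have nothing to add for $t\geq3$. Since our argument needs a small factor, it does not apply to primes.

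\section{Local divisor densities}

We first fix notation for a single field $K$ of degree $n$, with ring of integers $\OO$ and class number $h_K$. The residue of $\zeta_K$ at $1$ is $\kappa_K$. Choose an integral basis containing $1$, let $\|z\|$ be the largest absolute value of a coordinate of $z$, and put $\B(M)=\{z\in\OO:\|z\|\leq M\}$.

Gothic letters denote non-zero ideals, and $|\ga|$ is the norm of $\ga$. Functions of ideals, such as $\tau_k$ and $\mu$, are applied to a non-zero element through the ideal it generates. By the unit theorem, a principal fractional ideal $\ga$ has a \emph{balanced} generator, all of whose conjugates have size $\asymp|\ga|^{1/n}$. Non-zero elements of $\ga$ satisfy $\|z\|\gg|\ga|^{1/n}$, so a packing argument gives
\begin{equation}\label{packing}
\#\{z\in\ga:0<\|z\|\leq M\}\ll M^n/|\ga|\qquad(M>0).
\end{equation}
We use freely the asymptotic count of ideals and the prime ideal theorem for ideal classes. The letters $c$ and $C$ denote small and large positive constants, which may change from one statement to the next.

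Define normalised Ramanujan sums $\gamma_\gq$ by either of the equivalent relations
\begin{equation}\label{ramanujan}
\gamma_\gq(z)=\sum_{\gee\mid\gq}\mu(\gq/\gee)\frac{|\gee|}{|\gq|}1_{\gee\mid z},\qquad
1_{\ga\mid z}=\sum_{\gq\mid\ga}\frac{|\gq|}{|\ga|}\gamma_\gq(z).
\end{equation}
They are multiplicative in $\gq$, and $\gamma_{\gp^j}=1_{\gp^j\mid z}-|\gp|^{-1}1_{\gp^{j-1}\mid z}$. In particular $|\gamma_\gq|\leq1$.

Now let $\Psi$ be a system. For tuples $\gb=(\gb_i)$ and $\gq=(\gq_i)$ of ideals of the rings $\OO_i$, write $|\gb|=\prod_i|\gb_i|$ and define the \emph{local density}
$$\sigma(\gb,\gq)=\int_{\widehat\Z^d}\prod_{i=1}^t1_{\gb_i\mid\psi_i(\xi)}\,\gamma_{\gq_i}(\psi_i(\xi))\,d\xi .$$
It is the product of its components at the rational primes. Fix a finite set of \emph{exceptional} primes containing those that occur in the $c_j$. Let $\mathcal S$ be the set of tuples $\gb$ such that no other prime divides $|\gb|$ exactly once.

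\begin{lemma}[Dependent divisibility events]\label{local-lemma}
Let $c=1/16t$. For every prime $p$,
\begin{equation}\label{local-sum}
\sum(|\gb||\gq|)^{c}\,|\sigma(\gb,\gq)|\ll p^{-3/2},
\end{equation}
where the sum is over the pairs for which $|\gb||\gq|>1$ is a power of $p$ and $|\gb|\neq p$. If $|\gb|=p$ and $p$ is large, then $\sigma(\gb,1)=1/p$. Moreover,
\begin{equation}\label{global-sum}
\sum_{\gb\in\mathcal S}\sum_\gq(|\gb||\gq|)^{c}\,|\sigma(\gb,\gq)|\ll1 .
\end{equation}
These estimates are uniform in the constant terms.
\end{lemma}

\begin{proof}
Since $\psi_i$ is full, the event $\ga\mid\psi_i(\xi)$ has probability $O(1/|\ga|)$. The probability is exactly $1/|\ga|$ when $|\ga|$ is coprime to the order of the cokernel. Hence, if $p^j$ is the largest of the norms $|\gb_i|$ and $|\gq_i|$, then $\sigma(\gb,\gq)\ll p^{-j}$. There are $j^{O(1)}$ such pairs, each with weight at most $p^{j/8}$. The terms with $j\geq2$ therefore contribute $O(p^{-7/4})$, whether or not $|\gb|=p$.

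There are $O(1)$ terms with $j=1$, and we may assume that $p$ is large. Let $\gp_i\subset\OO_i$ and $\gp_{i'}\subset\OO_{i'}$ have norm $p$, where $i\neq i'$. They are the preimages of one prime of a fixed Galois field under suitable embeddings $e_i$ and $e_{i'}$. The linear forms $e_i\dot\psi_i$ and $e_{i'}\dot\psi_{i'}$ have different kernels on $\Z^d$, so they are not proportional. They stay so modulo that prime when $p$ is large. Thus the events $\gp_i\mid\psi_i(\xi)$ and $\gp_{i'}\mid\psi_{i'}(\xi)$ are independent.

It follows that $\sigma\ll p^{-2}$ if two of the $\gb_i$, or two of the $\gq_i$, are non-trivial. In the remaining case of \eqref{local-sum}, $\gb$ is trivial and exactly one $\gq_i$ is not, and then $\sigma=0$. This proves \eqref{local-sum}. Taking the Euler product gives \eqref{global-sum}.
\end{proof}

\section{Some arithmetical lemmas and a reduction}

This section reduces the Main Theorem to a statement about divisors that have a small factor. Put
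$$w=\exp\big((\log\log N)^2\big),\qquad y=N^{1/(\log\log N)^3},\qquad D_0=N^{1/\log\log N}.$$
Here $y$ and $D_0$ play the roles that they have in the arguments of \cite{erdos,matthiesen}. A quantity is \emph{negligible} if it is $O_A((\log N)^{-A})$ for every $A$. A function $f$ on $\OO$ is \emph{divisor-bounded} if $f(0)=0$ and $|f(z)|\leq(\tau(z)\log N)^{O(1)}$ otherwise. Densities and averages over $x$ refer to $[-N,N]^d\cap\Z^d$. Each fibre of $\psi_i$ contains $O(N^{d-n_i})$ points of this box.

\begin{lemma}[Moment bound]\label{moment-lemma}
Let $g$ be a multiplicative function of ideals with $1\leq g\leq\tau^{O(1)}$, and let $M\ll N$. Then
$$\sum_{0\neq z\in\B(M)}g(z)\ll M^n\exp\Big(\sum_{|\gp|\leq N^{n+1}}\frac{g(\gp)-1}{|\gp|}\Big).$$
\end{lemma}

\begin{proof}
Write $g=1*g'$, apply \eqref{packing}, and bound $\sum_\ga|g'(\ga)|/|\ga|$ by its Euler product.
\end{proof}

In particular, every moment of a divisor-bounded function of $\psi_i(x)$ is $(\log N)^{O(1)}$. By H\"older's inequality, a set of negligible density makes a negligible contribution to the mean of a product of such functions.

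\begin{lemma}[The exceptional set]\label{exceptional-lemma}
Call an ideal \emph{smooth} if its prime factors have norm at most $y$. Let $\mathcal E$ be the set of $x$ such that, for some $i$, either $|\Nm(\psi_i(x))|\leq N^{n_i}/D_0$ or $\psi_i(x)$ has a smooth divisor of norm greater than $D_0$. Then $\mathcal E$ has negligible density.
\end{lemma}

\begin{proof}
In the first case some conjugate of $\psi_i(x)$ is at most $ND_0^{-1/n_i}$, which happens with density $O(D_0^{-1/n_i})$. In the second case we use \eqref{packing} and Rankin's bound
\begin{equation}\label{rankin}
\sum_{\substack{\gd\text{ smooth}\\|\gd|>D_0}}\frac1{|\gd|}\leq D_0^{-1/\log y}\prod_{|\gp|\leq y}\big(1-|\gp|^{-1+1/\log y}\big)^{-1}\ll\frac{(\log N)^{O(1)}}{w}.\qedhere
\end{equation}
\end{proof}

\subsection*{Truncated divisor functions}
Let $\PP$ be the set of principal prime ideals with $w<|\gp|\leq y$, so that
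\begin{equation}\label{P-sum}
\sum_{\gp\in\PP}\frac1{|\gp|}=\Big(\frac1{h_K}+o(1)\Big)\log\log N.
\end{equation}
Let $\DD$ be the set of products $\gd$ of primes in $\PP$ with $1<|\gd|\leq D_0$. Fix a sign and put $Y=N^nD_0^{\pm3}$. Let $\alpha(\ga)$ be $k$ times the number of factorisations $\ga=\ga_1\cdots\ga_{k-1}$ such that $\ga_1$ has no factor in $\PP$ and
$$|\ga|\max_j|\ga_j|\leq Y.$$
Note that $\alpha$ is supported on $|\ga|\leq Y^{1-1/k}$. For $z\neq0$ define
$$R(z)=\sum_{\ga\mid z}\alpha(\ga),\qquad S(z)=\sum_{\ga\mid z}(1_\DD*\alpha)(\ga),$$
and put $R(0)=S(0)=0$. We write $R_i$ and $S_i$ for these functions when $K=K_i$. Clearly $R+S\leq k\tau_k$.

If $x\notin\mathcal E$ and $z=\psi_i(x)$, then
\begin{equation}\label{sandwich}
R(z)+S(z)\geq\tau_k(z)\ \text{ for the sign }+,\qquad R(z)+S(z)\leq\tau_k(z)\ \text{ for the sign }-.
\end{equation}
To see this, write a factorisation of $z$ into $k$ ideals as $(\gd\ga_1)\ga_2\cdots\ga_k$, where $\gd$ is the $\PP$-part of the first factor. Then $|\gd|\leq D_0$. With the sign $+$, every factorisation in which the last factor has maximal norm is counted. With the sign $-$, the last factor has strictly the largest norm in every factorisation that is counted, because $D_0^2Y<|\Nm(z)|$. Symmetry gives \eqref{sandwich}.

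\subsection*{From ideals to integers}
For a tuple of ideals $\gz=(\gz_i)$ put
$$\rho(\gz)=\prod_{j=1}^r\tau_k\Big(|c_j|\prod_{i\in I_j}|\gz_i|\Big)\Big/\prod_{i=1}^t\tau_k(\gz_i),$$
where $\tau_k$ vanishes at non-integers. Thus $\prod_j\tau_k(F_j(x))=\rho(\Psi(x))\prod_i\tau_k(\psi_i(x))$ when no $\psi_i(x)$ is zero. We have $\tau_k(ab)\leq\tau_k(a)\tau_k(b)$ and $\tau_k(p^{ev})\leq e^{k-1}\tau_k(p^v)$ for positive integers $e$. Therefore
\begin{equation}\label{rho-bound}
0\leq\rho(\gz)\ll\prod_i\rho^*(\gz_i),\qquad\text{where }\ \rho^*(\ga)=\prod_{\gp\mid\ga}(\deg\gp)^{k-1}.
\end{equation}

The function $\rho$ is a product of uniformly bounded components $\rho_p$. For unexceptional $p$ we have $\rho_p(\gz)=1$ unless $p^2$ divides $|\gz|$. By M\"obius inversion,
$$\rho(\gz)=\sum_{\gb_i\mid\gz_i\ (i\in[t])}\rho'(\gb),$$
where $\rho'$ is supported on $\mathcal S$ and $\rho'(\gb)\ll\prod_i\tau(\gb_i)^{O(1)}$. Let $\rho_Z$ be the part of this sum with $|\gb|\leq Z$.

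\begin{lemma}[Large repeated factors are rare]\label{square-lemma}
Let $1\leq Z\leq N^{1/2}$. Among the $x$ for which no $\psi_i(x)$ vanishes, those with $\rho(\Psi(x))\neq\rho_Z(\Psi(x))$ have density $O(Z^{-c})$.
\end{lemma}

\begin{proof}
For such an $x$ there is $\gb\in\mathcal S$ with $|\gb|>Z$ and $\gb_i\mid\psi_i(x)$ for all $i$. If $|\gb|\leq N$, this event has density $O(\sigma(\gb,1))$. By \eqref{global-sum}, these $\gb$ contribute $O(Z^{-c})$ in total.

Put $n=\max_in_i$ and $P_0=N^{1/(2n+2)}$. Suppose that $|\gb|>N$ and that no prime factor of $|\gb|$ exceeds $P_0$. We can remove one or two prime ideals at a time so as to stay in $\mathcal S$, dividing $|\gb|$ by at most $N^{1/2}$ at each step. This brings us back to the previous case.

There remain the $x$ for which $p^2\mid\prod_i\Nm(\psi_i(x))$ for some $p>P_0$. If $p^2$ divides one of the norms, then \eqref{packing} bounds the density by $O(\sum_{p>P_0}p^{-2})$. Otherwise $p$ divides two norms, with indices $i$ and $j$. After interchanging them if necessary, there is $v\in\ker\dot\psi_j\setminus\ker\dot\psi_i$. On a line $x+\Z v$ the norm of $\psi_j$ is a non-zero constant, which has $O(1)$ prime factors $p>P_0$. The norm of $\psi_i$ is a polynomial with leading coefficient $\Nm(\dot\psi_i(v))\neq0$. Each such $p$ therefore divides it at $O(N/P_0)$ points of the line inside the box. The total density is $O(1/P_0)$.
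\end{proof}

\begin{lemma}[Divisors without a small factor]\label{R-lemma}
For every $i_0$,
$$\E_x\,\rho(\Psi(x))\,R_{i_0}(\psi_{i_0}(x))\prod_{i\neq i_0}\tau_k(\psi_i(x))=o\big((\log N)^{t(k-1)}\big).$$
\end{lemma}

\begin{proof}
By \eqref{rho-bound} the summand is $O(\prod_ig_i(\psi_i(x)))$. Here $g_i=\rho^*\tau_k$, except that in $g_{i_0}$ we replace $\tau_k$ by $\tau_{k-1}$ at the powers of primes in $\PP$. We may discard $\mathcal E$.

Factorise $g_i=g_i^{\flat}g_i^{\sharp}$ according to the primes of norm at most $y$ and those of larger norm. By Lemma \ref{moment-lemma}, every moment of $\prod_ig_i^\sharp(\psi_i(x))$ is $(\log\log N)^{O(1)}$.

Let $q>1$ and write $(g_i^\flat)^q=1*g_i'$. For $x\notin\mathcal E$, only divisors of norm at most $D_0$ occur in this convolution. Lemma \ref{local-lemma} and \eqref{P-sum} then give
$$\E_x1_{x\notin\mathcal E}\prod_ig_i^\flat(\psi_i(x))^q\ll\sum_\gb\sigma(\gb,1)\prod_i|g_i'(\gb_i)|\ll(\log N)^{t(k^q-1)-1/h+o(1)},$$
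where $h$ is the class number of $K_{i_0}$. The lemma follows from H\"older's inequality on taking $q$ close to $1$.
\end{proof}

Combining \eqref{sandwich} with Lemmas \ref{exceptional-lemma}, \ref{square-lemma} and \ref{R-lemma} gives the reduction.

\begin{proposition}\label{reduction}
Let $Z$ be a sufficiently large fixed power of $\log N$. The Main Theorem holds provided that, for each choice of sign, its asymptotic formula holds for
\begin{equation}\label{reduced-sum}
\sum_{x\in\Omega\cap\Z^d}\rho_Z(\Psi(x))\prod_{i=1}^tS_i(\psi_i(x)).
\end{equation}
\end{proposition}

\section{A periodic model for the divisor function}

For a finitely supported function $\alpha$ of ideals put $f_\alpha(z)=\sum_{\ga\mid z}\alpha(\ga)$. By \eqref{ramanujan},
$$f_\alpha=\sum_\gq\widehat\alpha(\gq)\gamma_\gq,\qquad\text{where }\ \widehat\alpha(\gq)=\sum_\gm\frac{\alpha(\gq\gm)}{|\gm|}.$$
Let $f_\alpha^Q$ be the part of this expansion with $|\gq|\leq Q$. By M\"obius inversion, $f_\alpha^Q=f_{\alpha^Q}$, where
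\begin{equation}\label{truncated-coefficients}
\alpha^Q(\ga)=\sum_{|\ga\gm|\leq Q}\frac{\mu(\gm)\widehat\alpha(\ga\gm)}{|\gm|}
\qquad\text{and}\qquad\widehat{\alpha^Q}(\gq)=\widehat\alpha(\gq)1_{|\gq|\leq Q}.
\end{equation}
Suppose that $\alpha$ is supported on norms $N^{O(1)}$ and bounded by $(\tau\log N)^{O(1)}$. Then $\widehat\alpha$, $\alpha^Q$ and, away from $0$, $f_\alpha^Q$ satisfy the same type of bound, with exponents independent of $Q$.

Our model for $S$ is $S^Q=f^Q_{1_\DD*\alpha}$, where $\alpha$ is as in the previous section and $Q$ is a power of $\log N$.

\subsection*{Uniformity along lines}
Let $\Phi$ be a function on a product of $s$ finite probability spaces. Its cut norm and its box norm are
$$\|\Phi\|_{\rm cut}=\sup\Big|\E_h\Phi(h)\prod_{l=1}^sb_l(h)\Big|,\qquad
\|\Phi\|_{\rm box}^{2^s}=\E_{h^0,h^1}\prod_{\iota\in\{0,1\}^s}\mathcal C^{|\iota|}\Phi(h_1^{\iota_1},\dots,h_s^{\iota_s}).$$
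The supremum is over functions $b_l$ with $|b_l|\leq1$ that do not depend on $h_l$, and $\mathcal C$ is complex conjugation. The box norm satisfies the triangle inequality, and $\|\Phi\|_{\rm cut}\leq\|\Phi\|_{\rm box}\leq\|\Phi\|_{L^{2^s}}$; see \cite[Appendix B]{gt-linear}.

Let $s\geq2$ and let $\omega=(\omega_1,\dots,\omega_s)$ be a tuple of non-zero elements of $\OO$. For $f:\OO\to\C$ we define the seminorm
$$[f]_{\omega,H,M}=\sum_{z\in\B(M)}\big\|f(z+h_1\omega_1+\dots+h_s\omega_s)\big\|_{\rm cut},$$
with $h$ uniform in $[H]^s$. The test functions $b_l$ may depend on $z$. If $H\leq M$, the seminorm is at most the sum of $|f|$ over $\B(O_\omega(M))$.

\begin{lemma}[Generalised von Neumann inequality]\label{neumann}
Let $\psi:\Z^d\to\OO$ be full and map $[-N,N]^d\cap\Z^d$ into $\B(M)$, where $M\asymp N$. Let $v_l$ and $G_l$ be as in Theorem \ref{bounded-theorem}, with $s\geq2$, and put $\omega_l=\dot\psi(v_l)$. For every character $\chi$ of $\Z^d$ and every $1\leq H\leq N$,
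\begin{multline*}
N^{-d}\Big|\sum_{x\in\Omega\cap\Z^d}f(\psi(x))\chi(x)\prod_lG_l(x)\Big|\\
\ll N^{-n}[f]_{\omega,H,M}+\Big(\frac HN\Big)^{1/2}\Big(N^{-n}\sum_{z\in\B(O(N))}|f(z)|^2\Big)^{1/2}.
\end{multline*}
\end{lemma}

\begin{proof}
Replace $x$ by $x+h_1v_1+\dots+h_sv_s$ in the summand and average over $h\in[H]^s$. This affects only the $O(HN^{d-1})$ points within $O(H)$ of the boundary of $\Omega$, and Cauchy--Schwarz bounds their contribution by the second term. For fixed $x$, the factor $G_l$ does not depend on $h_l$. The character is the product of a function independent of $h_1$ and one independent of $h_2$. The average over $h$ is therefore at most the cut norm at $z=\psi(x)$.
\end{proof}

The case $s<2$ is reduced to this one by adding constant functions $G_l$. The heart of the paper is the following estimate, which is proved in Section \ref{final-section}.

\begin{proposition}\label{key-proposition}
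Fix $\omega$. Let $M\asymp N$, $M\geq N$ and $H=\lfloor N/w\rfloor$. There are $c,C>0$ such that, for every fixed $B>0$ and $Q=(\log N)^B$,
$$[S-S^Q]_{\omega,H,M}\ll_BN^nQ^{-c}(\log N)^C.$$
\end{proposition}

\begin{proof}[Proof of the Main Theorem from Proposition \ref{key-proposition}]
Order the maps by increasing rank of the kernel. Since the kernels are distinct, for $i<j$ there is a vector in $\ker\dot\psi_j\setminus\ker\dot\psi_i$. For $i=1,\dots,t$ in turn, we replace $S_i$ by $S_i^{Q_i}$ in \eqref{reduced-sum}.

At step $i$, the product of $\rho_Z$ and the factors already replaced is a linear combination of characters of $\Z^d$. The coefficients have absolute sum $(\log N)^{O(1)}$. Cut off the values of the later functions $S_j$ at a sufficiently large power of $\log N$. By Lemma \ref{moment-lemma} this changes the sum by $o(N^d)$, and the power needed does not depend on $Q_i$. Now apply Lemma \ref{neumann} to $f=S_i-S_i^{Q_i}$, with the later factors as the $G_l$. By Proposition \ref{key-proposition}, the replacement costs $o(N^d)$ once $Q_i$ is a sufficiently large power of $\log N$.

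The resulting summand is a combination of periodic functions whose periods are $(\log N)^{O(1)}$. Write $\widehat S_i$ for the coefficients of $S_i$. Counting lattice points, we find that \eqref{reduced-sum} equals
\begin{equation}\label{periodic-sum}
\vol(\Omega)\sum_{|\gb|\leq Z}\ \sum_{|\gq_i|\leq Q_i}\rho'(\gb)\,\sigma(\gb,\gq)\prod_i\widehat S_i(\gq_i)+o(N^d).
\end{equation}

We evaluate $\widehat S(\gq)$ for a single field. As $1_\DD*\alpha\leq k\tau_{k-1}$, we have
\begin{equation}\label{S-hat-bound}
\widehat S(\gq)\ll\tau_{k-1}(\gq)(\log N)^{k-1}.
\end{equation}
Let $\gq$ be fixed. By \eqref{rankin} and \eqref{P-sum}, the ideals of norm at most $Y$ whose $\PP$-part is not in $\DD$ have reciprocal norms summing to $o(\log N)$. So, up to $o((\log N)^{k-1})$, the coefficient $\widehat S(\gq)$ is $k|\gq|$ times the sum of $|\ga_1\cdots\ga_{k-1}|^{-1}$ over all tuples with
$$\gq\mid\ga_1\cdots\ga_{k-1},\qquad|\ga_1\cdots\ga_{k-1}|\max_j|\ga_j|\leq N^{n+o(1)}.$$
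The region $\sum_ju_j+\max_ju_j\leq1$ in $\R_{\geq0}^{k-1}$ has volume $1/k!$. Splitting off from each $\ga_j$ its part at the primes dividing $\gq$ and counting ideals, we obtain
$$\widehat S(\gq)=(\vartheta(\gq)+o(1))\frac{(\kappa_Kn\log N)^{k-1}}{(k-1)!}.$$
Here $\vartheta$ is multiplicative, with
$$\vartheta(\gp^j)=\Big(1-\frac1{|\gp|}\Big)^{k-1}\sum_{l\geq0}\frac{\tau_{k-1}(\gp^{j+l})}{|\gp|^{l}}.$$

By \eqref{S-hat-bound} and \eqref{global-sum}, we may pass to the limit term by term in \eqref{periodic-sum}, uniformly in the constant terms. The limiting series is an absolutely convergent Euler product. From \eqref{ramanujan},
$$\sum_{j\geq0}\vartheta(\gp^j)\gamma_{\gp^j}(z)=(1-|\gp|^{-1})^{k-1}\tau_k(\gp^{v_\gp(z)}).$$
Together with the definition of $\rho$, this shows that the factor at $p$ is
$$\beta_p\prod_{i=1}^t\bigg(\frac{\prod_{\gp\mid p}(1-|\gp|^{-1})}{1-p^{-1}}\bigg)^{k-1},$$
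where the inner product is over primes of $K_i$. By Mertens' theorem for $K_i$, the product over $p$ of the $i$-th fraction is $1/\kappa_{K_i}$. The residues therefore cancel. Every $\beta_p$ is positive, so $\prod_p\beta_p$ converges to a positive number. Proposition \ref{reduction} completes the proof.
\end{proof}

\section{The level of distribution of dual functions}

The aim of this section is a power saving for $f_\alpha-f_\alpha^Q$ on the whole ring, when $\alpha$ is arbitrary and its support is nearly as large as possible. We begin with small moduli, where a direct computation suffices.

\begin{lemma}[Small moduli]\label{small-lemma}
Fix $s\geq2$ and $\omega$, and put $c=2^{-s-5}$ and $\eta=2^{-s}/12$. Let $M^{1/2}\leq H\leq M$, $Q\geq1$ and
$$f=\sum_{Q<|\gq|\leq M^\eta}\beta(\gq)\gamma_\gq,\qquad|\beta(\gq)|\leq|\gq|^c.$$
Then $[f]_{\omega,H,M}\ll M^nQ^{-c}$.
\end{lemma}

\begin{proof}
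We may assume $Q\leq M^\eta$. By H\"older's inequality,
$$\Big(\frac{[f]_{\omega,H,M}}{|\B(M)|}\Big)^{2^s}\leq\E_{z\in\B(M)}\E_{h^0,h^1\in[H]^s}\prod_\iota\mathcal C^{|\iota|}f\Big(z+\sum_lh_l^{\iota_l}\omega_l\Big).$$
The $2^s$ maps on the right are full. Their kernels are distinct, because they involve different sets of the variables $h_l^j$. So they form a system.

Expand the product. There are $O(M^{2^s\eta})$ tuples $\gq$, and both the coefficient and the period of each term are at most $M^{2^s\eta}$. Replacing each average by $\sigma(1,\gq)$ therefore costs $O(M^{3\cdot2^s\eta}/H)=O(M^{-1/4})$ in total. Since $|\gq|>Q^{2^s}$, the main terms sum to $O(Q^{-2^sc})$ by \eqref{global-sum}.
\end{proof}

We need a class of test functions that is closed under products and dilations. Fix $s\geq2$. For a function $g$ on an abelian group $\Gamma$, let $\|g\|_*$ be the infimum of those $\Lambda\geq0$ for which there is a representation
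$$g(u_1+\dots+u_s)=\Lambda\,\E_\theta\prod_{l=1}^sb_{l,\theta}(u_1,\dots,u_s)\qquad\text{for all }u\in\Gamma^s.$$
Here $\theta$ ranges over a probability space, $|b_{l,\theta}|\leq1$, and $b_{l,\theta}$ does not depend on $u_l$. The norm has the following properties.
\begin{enumerate}
\item It dominates the supremum norm and is subadditive, submultiplicative and invariant under conjugation. It does not increase under composition with a homomorphism. These are immediate from the definition.
\item Characters have norm $1$. By Fourier expansion, the indicator of a subgroup of finite index has norm at most $1$. Likewise $\|1_{\B(M)}\|_*\ll(\log2M)^n$, and $\phi(z/M)$ has norm $O_\phi(1)$ on any lattice in $K\otimes\R$ if $\phi$ is smooth and compactly supported.
\item Extension by zero from a subgroup of bounded index increases the norm by a bounded factor. To see this, split according to the cosets of $u_1,\dots,u_s$.
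\item If $\Gamma$ is finite, the dual function
$$f^\dagger(x)=\E_{h\in\Gamma^s}\prod_{\iota\neq0}\mathcal C^{|\iota|}f(x+\iota\cdot h)$$
has norm at most $\|f\|_\infty^{2^s-1}$. This follows on substituting $h_l-u_l$ for $h_l$.
\end{enumerate}

If $g$ is supported on $\B(M)$ and $H=\lfloor M/s\rfloor$, then averaging over the shifts $h_1+\dots+h_s$ gives $|\sum fg|\leq\|g\|_*[f]_{(1,\dots,1),H,2M}$. For $f$ as in Lemma \ref{small-lemma} we conclude that
\begin{equation}\label{small-dual}
\sum_zf(z)g(z)\ll\|g\|_*M^nQ^{-c}.
\end{equation}

\begin{proposition}[Type I estimate]\label{typeI}
Fix $s\geq2$ and $0<\eps<1$, and let $c$ be as in Lemma \ref{small-lemma}. There is $\eta_0>0$ with the following property. Let $g$ be supported on $\B(M)$, let $\alpha$ be supported on $|\ga|\leq M^{n-\eps}$ with $|\alpha|\leq M^{o(1)}$, and let $1\leq Q\leq M^{\eta_0}$. Then
$$\Big|\sum_z\big(f_\alpha-f_\alpha^Q\big)(z)g(z)\Big|\leq\|g\|_*M^{n+o(1)}Q^{-c/2}.$$
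\end{proposition}

The idea is that the remainder attached to a modulus is itself a dual function of that modulus. By \eqref{small-dual}, we may therefore assume that the modulus has a small prime factor. By \eqref{small-dual} again, that factor may be deleted. Repeating this makes the modulus small.

\begin{proof}
Put $P=M^{\eta\min(\eta,\eps)/2n}$ and define $\eta_0$ by $M^{\eta_0}=P^{c/4}$. Assume $\|g\|_*\leq1$, and set
$$\widetilde g(\gq)=M^{-n}|\gq|\sum_zg(z)\gamma_\gq(z),\qquad
E(\ga)=M^{-n}|\ga|\sum_{z\in\ga}g(z)-\sum_{\gq\mid\ga,\ |\gq|\leq Q}\widetilde g(\gq).$$
By \eqref{packing}, both quantities are at most $M^{o(1)}$ for ideals of norm at most $M^n$. By \eqref{ramanujan},
\begin{equation}\label{E-identity}
M^{-n}\sum_z(f_\alpha-f_\alpha^Q)(z)g(z)=\sum_\ga\frac{\alpha(\ga)E(\ga)}{|\ga|}.
\end{equation}
Define
$$W(A)=\sup_{1\leq A'\leq A}\frac1{A'}\sum_{|\ga|\leq A'}|E(\ga)|^2.$$
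By Cauchy--Schwarz it suffices to show that $W(M^{n-\eps})\leq M^{o(1)}Q^{-c}$.

For $A\leq M^\eta$, take $\alpha(\ga)=1_{|\ga|\leq A}\overline{E(\ga)}|\ga|/A$ in \eqref{E-identity}. Then \eqref{small-dual} gives
\begin{equation}\label{base-case}
W(M^\eta)\leq M^{o(1)}Q^{-c}.
\end{equation}
We shall prove that, for $M^\eta<A\leq M^{n-\eps}$,
\begin{equation}\label{descent}
\sum_{A/2<|\ga|\leq A}|E(\ga)|^2\leq M^{o(1)}A\big(W(CA/P)+Q^{-c}\big).
\end{equation}
Together with \eqref{base-case}, this gives $W(A)\leq M^{o(1)}(W(CA/P)+Q^{-c})$. A bounded number of iterations then finishes the proof.

Fix integral representatives $\gc$ of the ideal classes. Below, $\gp$ runs over the primes with $P<|\gp|\leq2P$. For large $M$ these are coprime to each $|\gc|$.

\emph{Deleting a prime.} Let $|\ga|\leq CA/P$ and write $\ga=a\gc$ with $a$ balanced. The function $g_\ga(z)=1_\gc(z)g(az)$ has $\|g_\ga\|_*\ll1$, by (1) and (3). It is supported on $\B(M_1)$ for some $M_1\asymp M|\ga|^{-1/n}$, and $2P\leq M_1^\eta$. As $P>Q$, the ideals $\gp\ga$ and $\ga$ have the same divisors of norm at most $Q$. Hence
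$$E(\gp\ga)-E(\ga)=M^{-n}|\ga||\gp|\sum_z\gamma_\gp(z)g_\ga(z).$$
Applying \eqref{small-dual} with suitable phases gives $\sum_\gp|E(\gp\ga)-E(\ga)|\ll P^{1-c}$. Therefore
\begin{equation}\label{deleting}
\sum_\gp|E(\gp\ga)|^2\ll P|E(\ga)|^2+M^{o(1)}P^{1-c}.
\end{equation}

\emph{Inserting a prime.} Fix $\gc$. Choose a smooth function $\phi\geq0$, compactly supported in $(K\otimes\R)^\times$ and independent of $A$, such that $\phi(a/A^{1/n})=1$ for every balanced $a$ with $A/2<|a\gc|\leq A$. For $a\in\gc^{-1}$ put
$$U(a)=\phi(a/A^{1/n})E(a\gc).$$
On the support of the cut-off,
$$E(a\gc)=M^{-n}|\gc||\Nm(a)|\sum_{\substack{z\in\gc\\\|z\|\leq CMA^{-1/n}}}g(az)-\sum_{|\gq|\leq Q}\widetilde g(\gq)1_{a\in\gq\gc^{-1}}.$$
The first sum has $O(M^n/A)$ terms, each of norm at most $1$ as a function of $a$. Also $\phi(a/A^{1/n})|\Nm(a)|/A$ is a fixed smooth function of $a/A^{1/n}$. Thus (1) and (2) give $\|U\|_*\leq M^{o(1)}Q$, and so $\big\||U|^2\big\|_*\leq M^{o(1)}Q^2$.

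Transfer $|U|^2$ to $\OO$ by $a\mapsto|\gc|a$ and extend it by zero. We apply \eqref{small-dual} at a scale $\asymp A^{1/n}$, with $f=\sum_\gp\gamma_\gp$. This is allowed by the choice of $P$. Since $\sum_\gp1/|\gp|\gg1/\log P$, we obtain
$$\sum_a|U(a)|^2\leq M^{o(1)}\Big(\sum_\gp\sum_{a\in\gp\gc^{-1}}|U(a)|^2+AQ^2P^{-c}\Big).$$
In the double sum we have $a\gc=\gp\ga$ with $|\ga|\leq CA/P$, and each pair $(\gp,\ga)$ arises from $O(1)$ elements $a$. By \eqref{deleting}, the right-hand side is at most $M^{o(1)}A(W(CA/P)+Q^2P^{-c})$. Finally $Q^2P^{-c}\leq Q^{-c}$, and summing over $\gc$ gives \eqref{descent}.
\end{proof}

\section{Concatenation of directions}

Let $G$ be a finite abelian group, and let $\mu_1,\dots,\mu_s$ be probability measures on it. Write $\Delta_hf(x)=f(x)\overline{f(x+h)}$, and let $\mu^\pm$ be the law of the difference of two independent samples from $\mu$. Define the seminorm $\|f\|_{\mu_1,\dots,\mu_s}$ by
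$$\|f\|_{\mu_1,\dots,\mu_s}^{2^s}=\E_{x\in G}\|f(x+u_1+\dots+u_s)\|_{\rm box}^{2^s}=\E_{x\in G}\E_{h_l\sim\mu_l^\pm}\Delta_{h_1}\cdots\Delta_{h_s}f(x),$$
where $u_l$ has law $\mu_l$. It is at most $\|f\|_{L^{2^s}(G)}$, and it is the Gowers norm $\|f\|_{U^s(G)}$ when every $\mu_l$ is uniform.

The next lemma is a form of the concatenation theorem of Kuca \cite{kuca} and Kravitz, Kuca and Leng \cite{kkl}. We include their argument for completeness.

\begin{lemma}[Concatenation]\label{concatenation}
Given $s$ and $n$, there are integers $m$, $C$ and $s'\geq s$, and multisets $J_1,\dots,J_{s'}$ of elements of $[m]\times[s]$, each involving at least $n$ different first coordinates, with the following property. Let $I$ be a finite set, let $\mu_{i,l}$ be probability measures on $G$ for $i\in I$ and $l\in[s]$, and let $|f|\leq1$. Then
$$\big(\E_{i\in I}\|f\|_{\mu_{i,1},\dots,\mu_{i,s}}\big)^C\leq\E_{i_1,\dots,i_m\in I}\|f\|_{\nu_1,\dots,\nu_{s'}},$$
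where $\nu_j$ is the convolution of the measures $\mu_{i_a,l}$ over $(a,l)\in J_j$.
\end{lemma}

\begin{proof}
We first show that $X=\E_i\|f\|^{2^s}_{\mu_{i,1},\dots,\mu_{i,s}}$ satisfies
\begin{equation}\label{two-step}
X^{2^{2s-1}}\leq\E_{i,i'}\|f\|^{2^{2s-1}}_{\mu_{i,1}*\mu_{i',1},\ \mu_{i,2},\dots,\mu_{i,s},\ \mu_{i',2},\dots,\mu_{i',s}}.
\end{equation}
We have $X=\E_xf(x)\E_i\E_{h\sim\mu_{i,1}^\pm}\overline{f(x+h)}D_{i,h}(x)$, where
$$D_{i,h}(x)=\E_{h_l\sim\mu_{i,l}^\pm\ (2\leq l\leq s)}\prod_{0\neq\iota\in\{0,1\}^{s-1}}\mathcal C^{|\iota|}\Delta_hf\big(x+\iota\cdot(h_2,\dots,h_s)\big).$$
By Cauchy--Schwarz,
$$X^2\leq\E_{i,i'}\E_{h,h'}\E_x\,\Delta_{h-h'}f(x+h')\,D_{i,h}(x)\overline{D_{i',h'}(x)}.$$
For $s=1$ this is \eqref{two-step}. For $s\geq2$, write the shifts in the two functions $D$ as $u_l'-u_l$ and $v_l'-v_l$, and replace $x$ by $x+\sum_lu_l+\sum_lv_l$. Every factor other than the first is then independent of one of the $u_l$ or $v_l$. So the average over $x$ is at most the seminorm of $\Delta_{h-h'}f$ along the last $2s-2$ measures in \eqref{two-step}. As $h-h'$ has law $(\mu_{i,1}*\mu_{i',1})^\pm$, Jensen's inequality gives \eqref{two-step}.

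Now consider an average over several indices of a seminorm whose directions are convolutions of the $\mu_{i_a,l}$. Choose an index and a direction that involves it. Take differences along all directions not involving that index, and apply \eqref{two-step} and Jensen's inequality. This introduces a copy of the index. The chosen direction is replaced by its convolution with its copy, and every other direction involving the index is duplicated.

Call a direction \emph{simple} if it involves only one index, and let $r_a$ be the number of simple directions at the index $a$. Applying the operation to a simple direction at $a$ leaves $r_a-1$ simple directions at each of the two copies. It therefore decreases $\sum_a3^{r_a}$. After a bounded number of steps no direction is simple.

Finally, regard the whole tuple of indices as a single index and repeat. Each repetition at least doubles the least number of indices involved in a direction.
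\end{proof}

For non-zero $\delta\in\OO$, define $\delta_*f(z)=f(z/\delta)$ if $\delta\mid z$, and $\delta_*f(z)=0$ otherwise. The next result passes from uniformity on the ring to uniformity along lines.

\begin{proposition}[Type II estimate]\label{typeII}
Fix $\omega=(\omega_1,\dots,\omega_s)$. There are $s'\geq s$ and $c,C_0>0$ with the following property. Let $M\geq H\geq D\geq1$, $D/H\leq\theta\leq1$ and $V\geq1$. Put $M'=\lceil C_0MD^{-1/n}\rceil$, and identify $\B(M')$ with the group $G=\OO/(2M'+1)\OO$. Let $f:\OO\to\C$, and put $T=\|f1_{|f|>V}\|_{L^{2^{s'}}(G)}$. Then
$$M^{-n}\sum_\delta[\delta_*f]_{\omega,H,M}\ll\theta\|f\|_{L^1(G)}+T+V\Big(\frac1D+T+\Big(\frac{DM}{\theta H}\Big)^n\|f\|_{U^{s'+1}(G)}\Big)^c,$$
where $\delta$ runs over one balanced generator of each principal ideal with norm in $[D,2D)$.
\end{proposition}

\begin{proof}
Put $H'=\lfloor\theta H/D\rfloor$ and $\delta^*=\Nm(\delta)/\delta\in\OO$. In the cut norm defining $[\delta_*f]_{\omega,H,M}$, replace $h$ by $h+\Nm(\delta)h'$ and average over $h'\in[H']^s$. This alters a proportion $O(\theta)$ of the range of $h$. For fixed $h$, the test functions are still admissible as functions of $h'$. Hence
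$$[\delta_*f]_{\omega,H,M}\leq[\delta_*f]_{\Nm(\delta)\omega,H',CM}+O\big(\theta|G|\|f\|_{L^1(G)}\big),$$
provided that $C_0$ is large.

The function $h'\mapsto\delta_*f(z+\Nm(\delta)h'\cdot\omega)$ vanishes unless $\delta\mid z$. In that case it equals $f(z/\delta+h'\cdot\delta^*\omega)$, and these arguments lie in $\B(M')$. Let $\mu_{\delta,l}$ be the law in $G$ of $h\delta^*\omega_l$, for $h$ uniform in $[H']$. Bounding cut norms by box norms gives
$$[\delta_*f]_{\Nm(\delta)\omega,H',CM}\leq|G|\,\|f\|_{\mu_{\delta,1},\dots,\mu_{\delta,s}}.$$
Let $I$ be the set of all non-zero elements of $\B(C_1D^{1/n})$, with $C_1$ chosen so that $I$ contains our generators. Since $|I||G|\ll M^n$, it remains to bound $\E_{\delta\in I}\|f\|_{\mu_{\delta,1},\dots,\mu_{\delta,s}}$.

Put $f_1=f1_{|f|\leq V}$. Replacing $f$ by $f_1$ costs at most $T$. By Lemma \ref{concatenation} applied to $f_1/V$,
\begin{equation}\label{after-concatenation}
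\E_{\delta\in I}\|f_1\|_{\mu_{\delta,1},\dots,\mu_{\delta,s}}\leq V\big(\E_{\delta_1,\dots,\delta_m\in I}\|f_1/V\|_{\nu_1,\dots,\nu_{s'}}\big)^{1/C}.
\end{equation}

Each $\nu_j$ is a convolution that contains $n$ progressions with steps $\delta_a^*\omega_{l_a}$, for distinct indices $a$. The coordinates of $\delta^*$ are polynomials in those of $\delta$, and the values of $\delta^*$ span $K$. So the determinant of these $n$ steps is a non-zero polynomial in the $\delta_a$. It vanishes for a proportion $O(D^{-1/n})$ of the tuples.

Suppose that none of these determinants vanishes. The sums of one term from each of the $n$ progressions are then distinct. They have size $O(MD^{-1/n})$, so they remain distinct in $G$ if $C_0$ is large. Thus each $\nu_j$, and hence each $\nu_j^\pm$, is at most $\Lambda$ times the uniform measure, where
$$1\leq\Lambda=|G|/H'^n\ll(DM/\theta H)^n.$$
By Cauchy--Schwarz,
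$$\|f\|_{\nu_1,\dots,\nu_{s'}}^{2^{s'}}\leq\Lambda^{s'}\E_{h\in G^{s'}}\big|\E_x\Delta_{h_1}\cdots\Delta_{h_{s'}}f(x)\big|\leq\Lambda^{s'}\|f\|_{U^{s'+1}(G)}^{2^{s'}}.$$
Consequently $\|f_1\|_{\nu_1,\dots,\nu_{s'}}\leq T+\Lambda\|f\|_{U^{s'+1}(G)}$. For the other tuples we use $|f_1/V|\leq1$. Inserting these bounds in \eqref{after-concatenation} proves the proposition.
\end{proof}

\section{Non-correlation along lines}\label{final-section}

\subsection*{Divisor functions}

\begin{proof}[Proof of Proposition \ref{key-proposition}]
Take $s'$ from Proposition \ref{typeII}. Let $Q^\sharp=N^{\eta_1}$, where $\eta_1>0$ is sufficiently small in terms of $s'$, $k$ and $n$. Put $\alpha^\sharp=\alpha^{Q^\sharp}$, and define
$$f=f_\alpha-f_{\alpha^\sharp},\qquad S^\sharp=f_{1_\DD*\alpha^\sharp}$$
away from $0$, with $f(0)=S^\sharp(0)=0$. Then $f$ is divisor-bounded. The ideals in $\DD$ are principal, and
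$$S-S^\sharp=\sum_{(\delta)\in\DD}\delta_*f.$$

Split this sum into ranges $D\leq|\Nm(\delta)|<2D$, where $w/2\leq D\leq D_0$. To each range we apply Proposition \ref{typeII} with $\theta=1/w$ and $V=\exp((\log\log N)^{3/2})$. Here $M'=N^{1-o(1)}$ and $DM/\theta H=N^{o(1)}$. Lemma \ref{moment-lemma} gives $\|f\|_{L^1(G)}\leq(\log N)^{O(1)}$, and $T\ll_AV^{-A}$ for every $A$.

To bound the Gowers norm, write
$$\|f\|_{U^{s'+1}(G)}^{2^{s'+1}}=|G|^{-1}\sum_zf(z)g(z),\qquad g=1_{\B(M')}f^\dagger,$$
where $f^\dagger$ is the dual function of order $s'+1$ on $G$, pulled back to $\OO$. By properties (1), (2) and (4) of the norm, $\|g\|_*\leq N^{o(1)}$. The sequence $\alpha$ is supported on norms at most $Y^{1-1/k}\leq M'^{\,n-1/2k}$, so Proposition \ref{typeI} applies with $\eps=1/2k$. Our convention at $z=0$ changes the sum by at most $N^{n-1/2k+o(1)}$. We conclude that $\|f\|_{U^{s'+1}(G)}\ll N^{-c'}$ for some $c'>0$.

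Each range therefore contributes $O(N^n/V)$, and so
\begin{equation}\label{first-approximation}
[S-S^\sharp]_{\omega,H,M}\ll N^n(\log N)/V.
\end{equation}

It remains to compare $S^\sharp$ with $S^Q$. An ideal $\gq$ with $|\gq|\leq Q$ is coprime to every member of $\DD$, since $Q<w$. By \eqref{truncated-coefficients},
$$\widehat{1_\DD*\alpha^\sharp}(\gq)=\widehat\alpha(\gq)\sum_{\gd\in\DD}\frac1{|\gd|}=\widehat{1_\DD*\alpha}(\gq)\qquad(|\gq|\leq Q).$$
So, away from $0$, the difference $S^\sharp-S^Q$ is a combination of the $\gamma_\gq$ with $Q<|\gq|\leq D_0Q^\sharp$. Its coefficients are at most $(\tau(\gq)\log N)^{O(1)}$, with an exponent independent of $B$. Lemma \ref{small-lemma} gives
$$[S^\sharp-S^Q]_{\omega,H,M}\ll N^nQ^{-c}(\log N)^C,$$
since the convention at $0$ contributes only $O(N^{2\eta_1})$. Combined with \eqref{first-approximation}, this proves the proposition, and with it the Main Theorem.
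\end{proof}

\subsection*{Bounded multiplicative functions}
Following \cite{sun}, call $f:\OO\to\C$ \emph{multiplicative} if $f(zz')=f(z)f(z')$ whenever $\Nm(z)$ and $\Nm(z')$ are coprime. Call it \emph{aperiodic} if
$$\sup_{\mathcal A}\Big|\sum_{z\in\mathcal A\cap\B(N)}f(z)\Big|=o(N^n),$$
where $\mathcal A$ ranges over the products of $n$ arithmetic progressions in the coordinates of the integral basis.

\begin{theorem}[Sun {\cite[Theorem 1.12]{sun}}]\label{sun-theorem}
If $f$ is multiplicative and aperiodic and $|f|\leq1$, then, in these coordinates, $\|f\|_{U^s([N]^n)}\to0$ for every $s\geq2$.
\end{theorem}

Changing the signs of the basis elements preserves aperiodicity. Splitting $\B(M')$ into orthants and coordinate hyperplanes, we deduce that $\|f\|_{U^s(G)}\to0$ as $M'\to\infty$, with $G$ as in Proposition \ref{typeII}.

\begin{proof}[Proof of Theorem \ref{bounded-theorem}]
Let $H=\lfloor\eps N\rfloor$, with $0<\eps<1$ fixed, and take $M\geq N$ as in Lemma \ref{neumann}. By that lemma it suffices to show that $[f]_{\omega,H,M}=o(N^n)$.

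Fix a large $P$. Let $\pi$ run over balanced generators of the principal primes of norm at most $P$, and put $L=\sum_\pi1/|\Nm(\pi)|$. Then $L\to\infty$ with $P$. On $\B(O(N))$, the function $L^{-1}\sum_\pi1_{\pi\mid z}-1$ has mean square at most $1/L+o(1)$.

Let $p$ be the rational prime below $\pi$. We have $f(z)1_{\pi\mid z}=f(\pi)\pi_*f(z)$ unless $\pi\mid z$ and $p\mid\Nm(z/\pi)$. By \eqref{packing}, the non-zero exceptions have density $O(p^{-2})$. Therefore
$$M^{-n}[f]_{\omega,H,M}\leq\frac1L\sum_\pi M^{-n}[\pi_*f]_{\omega,H,M}+O(L^{-1/2})+o(1).$$
Apply Proposition \ref{typeII} to each range $D\leq|\Nm(\pi)|<2D$, with $V=1$ and $\theta=1/D$. By Theorem \ref{sun-theorem}, that range contributes $O(D^{-c})+o(1)$ to the sum over $\pi$ as $N\to\infty$. Summing over dyadic $D$ gives $\limsup M^{-n}[f]_{\omega,H,M}\ll L^{-1/2}$. Now let $P\to\infty$.
\end{proof}

The last ingredient is a standard consequence of Hecke's theory.

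\begin{lemma}\label{liouville-lemma}
The function $z\mapsto\lambda(\Nm(z))$ is aperiodic.
\end{lemma}

\begin{proof}
Let $\chi$ be a unitary Hecke character. The series $\sum_\ga\lambda(|\ga|)\chi(\ga)|\ga|^{-s}$ is $1/L(s,\chi)$ times an Euler product that converges absolutely for $\Re s>1/2$. Since $L(s,\chi)\neq0$ for $\Re s\geq1$, the Wiener--Ikehara theorem gives
\begin{equation}\label{hecke}
\sum_{|\ga|\leq X}\lambda(|\ga|)\chi(\ga)=o(X).
\end{equation}

Progressions with a large step have small density, and boxes can be approximated by smooth functions. It therefore suffices to show that
$$\sum_{z\equiv a\ (q)}\lambda(\Nm(z))\phi(z/N)=o(N^n)$$
for a fixed residue class and a fixed smooth $\phi$ with compact support in $(K\otimes\R)^\times$. After refining the class and discarding a set of arbitrarily small density, we may assume that the part $\gee$ of $(z)$ at the primes dividing $q$ is constant on the class.

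Collect the terms with the same ideal $\ga=z\gee^{-1}$. The resulting weight is a smooth function on a quotient of the id\`ele class group, and this quotient is the product of $\R_{>0}$ and a compact Lie group. Fourier expansion on the compact factor expresses the weight as a rapidly convergent sum of functions $\chi(\ga)W_\chi(|\ga|/N^n)$, with $W_\chi$ smooth and compactly supported. The claim follows from \eqref{hecke} by partial summation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{chowla-cor}]
The second assertion follows from Theorem \ref{bounded-theorem}, Lemma \ref{liouville-lemma} and the complete multiplicativity of $\lambda$. For the first, choose $i$ such that $\ker\dot\psi_i$ has least rank. No other kernel is contained in it, so the second assertion applies with $\psi=\psi_i$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{resultant-cor}]
Let $a$ be the leading coefficient of $G$, and let $\theta_i$ be a root of its $i$-th irreducible factor. Put $K_i=\Q(\theta_i)$ and $\psi_i(P)=a^mP(\theta_i)\in\OO_i$. The resultant is a constant rational multiple of $\prod_i\Nm(\psi_i(P))$. Each $\psi_i$ is full because $m+1\geq n_i$.

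The kernel of $\psi_i$ consists of the multiples of the $i$-th factor that have degree at most $m$. It determines that factor when $n_i\leq m$, and it is zero when $n_i=m+1$. The latter can happen only for $i=1$. The kernels are therefore distinct, and the Main Theorem and Corollary \ref{chowla-cor} apply.
\end{proof}

\end{document}
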